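\documentclass{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\fix}{Fix}
\newcommand{\mc}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\setminus}
\newcommand{\bd}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{theoremain}{Theorem}
\renewcommand{\thetheoremain}{\Alph{theoremain}}
\newtheorem{corollarymain}[theoremain]{Corollary}
\numberwithin{equation}{section}

\title[Mild dissipation in generic families]{Mild dissipation in generic families and applications to Tresser's conjecture}
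\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in a generic $C^r$ family of area-contracting embeddings of the disk, with $2\leq r\leq\infty$ and any finite number of parameters, every member is mildly dissipative. No smallness of the Jacobian is required. This answers a question of Crovisier and Pujals. Together with the work of Crovisier, Pujals and Tresser, it shows that in generic families every map on the boundary of zero entropy is infinitely renormalizable and has a cascade of doubling periods, as conjectured by Tresser. It also gives a $C^r$-generic closing lemma on the supports of invariant measures. The proof adapts an argument of Koropecki and Passeggi on translation lines to show that mild dissipation can only fail in the presence of a saddle connection or through a measure with a zero exponent. Both obstructions are then removed, for all parameters at once, by a random perturbation.
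\end{abstract}

\maketitle

\section{Introduction}

\subsection{Genericity of mild dissipation}

Let $\D$ be the closed unit disk of $\R^2$. A \emph{dissipative diffeomorphism} of $\D$ is a smooth embedding $f\colon \D\to\inter\D$ such that $|\det Df|<1$ everywhere. We write $\mc D^r$ for the space of those of class $C^r$, where $r\in\{2,3,\dots,\infty\}$. If an ergodic measure of $f$ is not carried by a hyperbolic sink, then almost every point $x$ has a one-dimensional stable manifold $W^s(x)$. Following Crovisier and Pujals \cite{CP}, one calls $f$ \emph{mildly dissipative} if, for every such measure and almost every $x$, both branches of $W^s(x)$ reach $\bd\D$. Stable manifolds then cut the disk as points cut an interval, and a good part of one-dimensional dynamics carries over to $f$ (see \cite{CP,CPT,CP-critical}).

This property has been verified under restrictions on the Jacobian: it holds for maps close to interval endomorphisms, and, by an argument from complex analysis, for H\'enon maps with Jacobian of modulus less than $1/4$. It also holds for Axiom A maps with transversality, and there are dissipative diffeomorphisms for which it fails \cite{CP}. Whether it is generic is left open in \cite{CP-survey}; see also \cite[Problem 1]{CP}. Our main result says that it is, and moreover that its failure has infinite codimension. By a \emph{$C^r$ family with $d$ parameters} we mean a $C^r$ map $(a,x)\mapsto f_a(x)$ on $[0,1]^d\times\D$ such that each $f_a$ is in $\mc D^r$.

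\begin{theoremain}\label{th:generic}
Let $2\leq r\leq\infty$ and $d\geq0$. The space of $C^r$ families with $d$ parameters has a dense $G_\delta$ subset consisting of families $(f_a)$ such that $f_a$ is mildly dissipative for every $a\in[0,1]^d$. In particular, a generic element of $\mc D^r$ is mildly dissipative.
\end{theoremain}

For finite $r$ we also prove a version in which ``generic'' is replaced by ``almost every''; see Theorem \ref{th:random}.

\subsection{Trapped branches and saddle connections}

Mild dissipation can only fail if some stable branches are contained in the attractor $\Lambda=\bigcap_{n\geq0}f^n(\D)$. We call such branches \emph{trapped}. Since $\Lambda$ has zero area, one would like to push them out of it by a perturbation. There are two difficulties. Uncountably many measures and parameters must be handled simultaneously, and a branch may accumulate on itself, so that the perturbation also moves the attractor. In the hyperbolic case we overcome them by planar topology. By a \emph{saddle connection} we mean a stable branch of a hyperbolic periodic saddle whose other end converges to a periodic point.

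\begin{theoremain}\label{th:connection}
Suppose that $f\in\mc D^2$ has no saddle connections, and that for every ergodic measure with a zero Lyapunov exponent, almost every point has no trapped stable branch. Then $f$ is mildly dissipative.
\end{theoremain}

For instance, a Kupka--Smale element of $\mc D^2$ whose ergodic measures are all hyperbolic is mildly dissipative.

The proof follows a scheme that Koropecki and Passeggi used in their Poincar\'e--Bendixson theorem for translation lines \cite[\S3.1 and \S4.3]{KP}. One passes to an extremal invariant continuum, on which all the relevant branches have to accumulate, and obtains a contradiction from their 4-branches lemma. In their setting the branches belong to an invariant disk of negative index. Here they belong to a saddle, which we find using Brouwer theory.

For measures with a zero exponent we use instead the slow growth of the derivative. A trapped branch then crosses a ball of radius $e^{-o(n)}$ which does not return to itself during $n$ iterates, whereas $f^n(\D)$ has exponentially small area. This leaves room for as many independent perturbations as we wish.

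\subsection{Doubling cascades and periodic points}

A map is in the \emph{boundary of zero entropy} if its topological entropy vanishes and it is a limit of maps with positive entropy. Tresser conjectured in 1983 that, generically, a dissipative diffeomorphism of the disk in this boundary has periodic orbits of periods $m2^j$ for some $m$ and all $j\geq0$ (see \cite{CP-survey,CPT}). Crovisier, Pujals and Tresser \cite{CPT} obtained this conclusion for mildly dissipative maps. Theorem \ref{th:generic} allows us to pass from that class to the whole space $\mc D^r$.

Recall from \cite{CPT} that $f$ is \emph{infinitely renormalizable} if it has a nested sequence of attracting periodic disks with unbounded periods. It is \emph{generalized Morse--Smale} if its periods are bounded and all the $\omega$-limit and $\alpha$-limit sets of its orbits are periodic orbits. Let $\mc Z^r\subset\mc D^r$ be the set of maps with zero entropy.

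\begin{theoremain}\label{th:tresser}
Let $2\leq r\leq\infty$ and $d\geq 0$. In a generic $C^r$ family with $d$ parameters, every member $f$ with zero entropy has the following properties:
\begin{itemize}
\item $f$ is generalized Morse--Smale or infinitely renormalizable;
\item the set of periods of $f$ is the union of a finite set and of finitely many cascades $\{m_i2^j:j\geq0\}$;
\item if $f$ is in the boundary of zero entropy, then it is infinitely renormalizable and has at least one cascade.
\end{itemize}
The same holds for all $f$ in a dense $G_\delta$ subset of the boundary of $\inter\mc Z^r$.
\end{theoremain}

The original formulation of the conjecture also predicts that generically there is only one cascade. As in \cite{CPT}, we obtain finitely many, and we do not address uniqueness. We also do not know whether the boundary of $\inter\mc Z^r$ is the whole boundary of $\mc Z^r$. Finally, our perturbations leave the H\'enon family, so they do not decide whether all dissipative H\'enon maps are mildly dissipative \cite[Question 6]{problems}.

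A second application, which follows at once from Theorem \ref{th:generic} and \cite[Theorems 3 and 4]{CP}, includes a closing lemma in arbitrary regularity.

\begin{corollarymain}\label{coro:closing}
Let $2\leq r\leq\infty$, and let $f$ be a generic element of $\mc D^r$, or any member of a generic $C^r$ family. Then the support of every invariant probability measure lies in the closure of the periodic points. Moreover, $f$ is semiconjugate to a continuous map of a compact real tree, by a map which is injective on non-atomic ergodic measures and preserves their entropies.
\end{corollarymain}

\section{Notation and preliminaries}

In this section and the next two, $f$ is an element of $\mc D^2$, which we extend to a homeomorphism of $\R^2$ using the Sch\"onflies theorem. Measures are invariant probability measures on $\D$. We denote by $B(z,R)$ the closed ball of center $z$ and radius $R$. A \emph{cross-cut} is an arc in $\inter\D$ joining two different points of $\bd\D$. It divides $\inter\D$ into two \emph{sides}.

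\subsection{The attractor}
The set $\Lambda=\Lambda(f)=\bigcap_{n\geq0}f^n(\D)$ is an invariant continuum of zero area, and its complement is connected.

\begin{lemma}\label{lem:attractor}
No compact subset of $\Lambda$ separates the plane. In particular, $\Lambda$ contains no simple closed curve, every subcontinuum of $\Lambda$ has a basis of neighborhoods which are closed topological disks, and the intersection of two subcontinua of $\Lambda$ is connected.
\end{lemma}

\begin{proof}
Since $\R^2\sm\Lambda$ is connected and dense, every set containing it is connected. The other assertions are classical consequences. For the last one, recall Janiszewski's theorem that two plane continua with disconnected intersection have a separating union.
\end{proof}

\subsection{Stable manifolds and trapped measures}\label{sec:stable}
Let $\mu$ be an ergodic measure with Lyapunov exponents $\lambda^-\leq\lambda^+$. Their sum is negative, and $\lambda^+<0$ only if $\mu$ is carried by a hyperbolic sink \cite{katok}. We say that $\mu$ is \emph{split} if $\lambda^-<\lambda^+$. This excludes only the sinks whose eigenvalues have equal moduli.

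We use the following form of the stable manifold theorem \cite{ruelle,FHY}. If $\mu$ is split, then for almost every $x$ the set
$$W^s(x)=\Big\{y:\limsup_{n\to\infty}\tfrac1n\log|f^n(y)-f^n(x)|\leq\lambda^-\Big\}$$
is an injectively immersed line, of class $C^1$ in $\D$. For a sink, it is the strong stable manifold. If $\lambda^-<-\beta<\min\{\lambda^+,0\}$, then for almost every $x$:
\begin{itemize}
\item[(S1)] for every compact arc $J$ of $W^s(x)$ in $\D$, the length of $f^n(J)$ is $O(e^{-\beta n})$;
\item[(S2)] there is $s(x)>0$, depending measurably on $x$, such that the points $y$ with $|f^n(y)-f^n(x)|\leq s(x)e^{-\beta n}$ for all $n\geq0$ lie in a compact arc of $W^s(x)$.
\end{itemize}
Two of these stable manifolds are equal or disjoint. If $\mu$ is non-atomic, each of them has measure zero. Otherwise we would have $f^k(x)\in W^s(x)$ for some $k>0$, so $(f^{kn}(x))_n$ would be a Cauchy sequence and a set of positive measure would converge to a periodic orbit. The same applies to the unstable manifolds when $\lambda^+>0$.

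The two halves of $W^s(x)\sm\{x\}$ are the \emph{stable branches} of $x$. We say that $\mu$ is \emph{trapped} if it is ergodic and split, and almost every point has a stable branch contained in $\Lambda$. By ergodicity, it is enough to check this on a set of positive measure.

\begin{lemma}\label{lem:trapped}
Let $\mu$ be a split ergodic measure which is not trapped. Then for almost every $x$,
\begin{itemize}
\item[(1)] no nondegenerate arc of $W^s(x)$ containing $x$ lies in $\Lambda$;
\item[(2)] both stable branches of $x$ meet $\bd\D$, so $W^s(x)$ contains a cross-cut through $x$.
\end{itemize}
In particular, if $f$ has no trapped measure other than sinks, it is mildly dissipative.
\end{lemma}

\begin{proof}
The map $f$ acts on the pairs $(x,\Gamma)$, where $\Gamma$ is a stable branch of $x$, and preserves the symmetric lift of $\mu$. For almost every pair, the maximal initial segment of $\{x\}\cup\Gamma$ contained in $\Lambda$ is a compact arc, possibly degenerate. These arcs are permuted by $f$, and their lengths tend to $0$ along orbits by (S1). By Poincar\'e recurrence they are degenerate, which proves (1). The set of pairs with $\Gamma\subset\D$ is forward invariant, hence invariant modulo a null set. So for almost every such pair, all preimages of $\Gamma$ lie in $\D$, that is, $\Gamma\subset\Lambda$. This proves (2).
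\end{proof}

\subsection{Branches of periodic points}\label{sec:branches}
Let $q\in\D$ be a periodic point which is not a hyperbolic sink. We call $q$ a \emph{saddle} if it is hyperbolic and \emph{neutral} otherwise. Let $F$ be an iterate of $f$ which fixes $q$ with positive eigenvalues. There are continuous coordinates $(u,v)$ centered at $q$ in which $\{u=0\}$ is an arc of $W^s(q)$ and
\begin{equation}\label{eq:chart}
F(u,v)=(\varphi(u),\psi(u,v)),\qquad |\psi(u,v)|\leq\lambda|v|,
\end{equation}
with $\varphi$ increasing and $\lambda<1$. For a saddle this is the Hartman--Grobman theorem. For a neutral point, one takes a center manifold as horizontal axis and its strong stable leaves as vertical lines \cite{HPS}.

A side $\{u>0\}$ or $\{u<0\}$ is \emph{repelling} if $|\varphi(u)|>|u|$ for all small $u$ of that sign. In that case, the union of the forward $F$-iterates of the corresponding horizontal half-axis is an \emph{unstable branch} of $q$. The unstable branches consist of the points other than $q$ whose backward $F$-orbit converges to $q$. Hence they do not depend on the coordinates, and they are contained in $\Lambda$.

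In Sections \ref{sec:lemmas} and \ref{sec:connection}, a \emph{periodic branch} is a stable or unstable branch of a saddle or of a neutral point. Two periodic branches of the same type are equal or disjoint. If $\Sigma\subset\Lambda$ is a periodic branch of $q$, we write $L(\Sigma)$ for its limit set at the end away from $q$. This is a periodic continuum, and $\ol\Sigma=\{q\}\cup\Sigma\cup L(\Sigma)$. The union of the iterates of a periodic set $Y$ is denoted by $\mc O(Y)$.

\subsection{Translation lines}
Let $F$ be an orientation-preserving homeomorphism of $\R^2$. A \emph{translation line} of $F$ is an injectively immersed line which is $F$-invariant and contains no fixed point. Every periodic branch is a translation line of an even iterate of $f$. We need two known results.

\begin{lemma}[{\cite[Proposition 3.6]{guillou}, \cite[\S2.9]{KP}}]\label{lem:guillou}
If $F$ has no fixed points, then each of its translation lines is embedded, i.e.\ disjoint from its two limit sets.
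\end{lemma}

\begin{lemma}[{4-branches lemma, \cite[Corollary 3.2]{KP}}]\label{lem:4branch}
Consider four pairwise disjoint translation lines of $F$, two converging to a fixed point $p$ in the future and two converging to $p$ in the past. If the two kinds alternate around $p$, then every point on which all four lines accumulate is fixed by $F$.
\end{lemma}

\section{Preliminary lemmas}\label{sec:lemmas}

\subsection{Two lemmas on lines}
The first lemma localizes Lemma \ref{lem:guillou} by a covering argument like the one in \cite{brown}. Note that the disk $U$ is not assumed to be invariant.

\begin{lemma}\label{lem:local}
Let $\Sigma$ be a translation line of an orientation-preserving homeomorphism $F$ of $\R^2$. If $\Sigma$ is contained in an open topological disk $U$ without fixed points, then $\Sigma$ is embedded.
\end{lemma}

\begin{proof}
The component $W$ of $\R^2\sm\fix(F)$ containing $U$ is invariant, since it contains $\Sigma$. Its universal cover is a plane, in which $U$ lifts homeomorphically to an open set $\tilde U$. Let $\tilde\Sigma\subset\tilde U$ be the lift of $\Sigma$, and let $\tilde F$ be a lift of $F|_W$ sending one point of $\tilde\Sigma$ into $\tilde\Sigma$. By uniqueness of path lifting, $\tilde\Sigma$ is a translation line of $\tilde F$. As $\tilde F$ has no fixed points, $\tilde\Sigma$ is embedded by Lemma \ref{lem:guillou}, and so is $\Sigma$.
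\end{proof}

The second is an elementary dissipative analogue of a result of Mather \cite{mather}.

\begin{lemma}\label{lem:contain}
If a periodic continuum $Y\subset\Lambda$ meets a periodic branch $\Sigma\subset\Lambda$, then $\Sigma\subset Y$.
\end{lemma}

\begin{proof}
Let $z\in Y\cap\Sigma$, and let $F$ be an iterate preserving both sets. By Lemma \ref{lem:attractor}, the arc of $\Sigma$ from $F^{-n}(z)$ to $F^n(z)$ has connected intersection with $Y$. Its endpoints are in $Y$, so the whole arc is. These arcs exhaust $\Sigma$.
\end{proof}

\subsection{Non-atomic measures}

\begin{lemma}\label{lem:hyperbolic}
A non-atomic ergodic measure with $\lambda^+>0$ is not trapped.
\end{lemma}

\begin{proof}
Taking a small piece of a Pesin block \cite{katok}, we find a set $P$ of positive measure and a rectangle with the following property. The local stable and unstable manifolds of points of $P$ cross the rectangle as nearly vertical and nearly horizontal graphs, respectively, and each stable graph meets each unstable graph exactly once. The unstable graphs are contained in $\Lambda$.

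If the measure is trapped, we may reduce $P$ and assume that, say, the upper stable branch of every point of $P$ lies in $\Lambda$. Choose $x_1,\dots,x_4\in P$ on four different stable manifolds and four different unstable manifolds, numbered so that their unstable graphs are ordered from bottom to top. The stable graphs of $x_1$ and $x_2$ meet the unstable graphs of $x_3$ and $x_4$ above $x_1$ and $x_2$. These four curves thus give a simple closed curve in $\Lambda$, contradicting Lemma \ref{lem:attractor}.
\end{proof}

\begin{lemma}\label{lem:crosscuts}
Let $\Gamma\subset\Lambda$ be a stable branch of a saddle. Every non-atomic ergodic measure $\mu$ with $\mu(\ol\Gamma)>0$ is trapped.
\end{lemma}

\begin{proof}
Otherwise, by Lemma \ref{lem:trapped} there are uncountably many points $y\in\ol\Gamma$ lying on pairwise disjoint cross-cuts $\gamma_y\subset W^s(y)$. Since $\mu$ is non-atomic, we may assume that none of these points converges to a periodic orbit, so each $\gamma_y$ is disjoint from $\Gamma$. Let $V_y$ be the side of $\gamma_y$ which does not contain $\Gamma$. It is disjoint from $\ol\Gamma$.

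Take $y\neq y'$. The cross-cut $\gamma_{y'}$ misses $\gamma_y$ and contains $y'\notin V_y$, so it misses $V_y$. Thus $V_y\cup\gamma_y$ is a connected set which misses $\gamma_{y'}$ and contains $y\notin V_{y'}$, and therefore it misses $V_{y'}$. We have found uncountably many pairwise disjoint nonempty open sets in the plane, which is absurd.
\end{proof}

\section{Trapped branches: proof of Theorem \ref{th:connection}}\label{sec:connection}

We assume that $f$ has no saddle connections and no trapped measure with a zero exponent. In particular, neutral points have no trapped stable branches. By Lemma \ref{lem:hyperbolic}, no non-atomic measure is trapped. So by Lemma \ref{lem:trapped} it remains to consider saddles.

Suppose for a contradiction that $\Gamma\subset\Lambda$ is a stable branch of a saddle $p$, and let $Z=\mc O(\ol\Gamma)$. By Lemma \ref{lem:crosscuts}, all ergodic measures on $Z$ are atomic. Hence \emph{every nonempty compact invariant subset of $Z$ contains a periodic point}.

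\subsection{Periodic points in $Z$}

\begin{claim}\label{cl:side}
The set $Z$ contains no hyperbolic sink. If a neutral point $q$ is in the closure of an iterate $\Gamma'$ of $\Gamma$, then near $q$ the line $\Gamma'$ lies on one side of $\{u=0\}$, and this side is repelling.
\end{claim}

\begin{proof}
Points of $\mc O(\Gamma)$ converge to the orbit of $p$, so they are not in the basin of a sink. If $q$ is neutral, $W^s(q)$ contains a cross-cut through $q$, which is disjoint from $\Gamma'$. So near $q$ the line $\Gamma'$ lies in one side, say $\{u>0\}$. If this side is not repelling, then $\varphi(t)\leq t$ for arbitrarily small $t>0$. The rectangle $[0,t]\times[-t,t]$ is then forward invariant under the map \eqref{eq:chart} and meets $\Gamma'$, so it meets the orbit of $p$. This is impossible for small $t$.
\end{proof}

In particular, if $q\in Z$ is periodic, every point of $Z$ near $q$ with $u\neq0$ is on a repelling side.

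\begin{claim}\label{cl:disjoint}
A stable periodic branch contained in $\Lambda$ is disjoint from every unstable branch.
\end{claim}

\begin{proof}
Suppose that two such branches share a point $z$, and let $F$ be an iterate preserving both. Their subarcs from $F^{-n}(z)$ to $F^n(z)$ have the same endpoints and connected intersection, so they coincide. Hence the two branches are equal. The stable one is trapped, so it belongs to a saddle, and it is a saddle connection.
\end{proof}

\begin{claim}\label{cl:limit}
Let $\Sigma\subset Z$ be a periodic branch. Every periodic point $q\in L(\Sigma)$ has an unstable branch contained in $L(\Sigma)$.
\end{claim}

\begin{proof}
Use the coordinates \eqref{eq:chart} at $q$, with $F(\Sigma)=\Sigma$. By a tail of $\Sigma$ we mean a half-line whose limit set is the one defining $L(\Sigma)$.

We first show that every tail has points with $u\neq0$ arbitrarily close to $q$. Otherwise, some tail meets a small open square $V$ centered at $q$ only inside $\{u=0\}$. Being injective and avoiding $q$, this tail cannot leave $V$ after entering it. It visits $V$ at arbitrarily late times, so a smaller tail lies in a vertical half-axis and converges monotonically to $q$. If $\Sigma$ is stable, it is a saddle connection. If $\Sigma$ is unstable, it contains an initial segment of a stable branch of $q$, hence that whole branch, contradicting Claim \ref{cl:disjoint}.

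So there are points $y_n\to q$ going to the end of $\Sigma$ with $u(y_n)\neq0$. By Claim \ref{cl:side} they lie on a repelling side. Fix a small $t>0$, and let $m_n\geq0$ be the first time with $|u(F^{m_n}(y_n))|\geq t$. By \eqref{eq:chart}, the points $F^{m_n}(y_n)$ accumulate at a point $w$ of an unstable branch of $q$. If $\Sigma$ is unstable, these points also go to the end of $\Sigma$, so $w\in L(\Sigma)$. If $\Sigma$ is stable, $w$ is a non-periodic point of $\ol\Sigma$ which is not in $\Sigma$ by Claim \ref{cl:disjoint}, so again $w\in L(\Sigma)$. We conclude by Lemma \ref{lem:contain}.
\end{proof}

\subsection{A minimal continuum}
Let $\mc C$ be the family of nonempty compact invariant sets $X\subset Z$ such that every periodic point of $X$ has an unstable branch contained in $X$. By Claim \ref{cl:limit}, it contains $\mc O(L(\Sigma))$ for every periodic branch $\Sigma\subset Z$, so it is nonempty. A periodic point has at most two unstable branches, so the intersection of a chain in $\mc C$ belongs to $\mc C$. By Zorn's lemma, $\mc C$ has a minimal element $X$.

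The set $X$ contains a periodic point, hence an unstable branch $\Sigma_0$. Let
$$K=L(\Sigma_0).$$
By Lemma \ref{lem:contain}, $\Sigma_0$ lies in one iterate of $\ol\Gamma$. Replacing $\Gamma$ by an iterate, we assume that $K\subset\ol\Gamma$.

\begin{claim}\label{cl:dense}
We have $\Sigma_0\subset K$, and $L(\Sigma)=K$ for every periodic branch $\Sigma\subset K$.
\end{claim}

\begin{proof}
Let $\Sigma$ be either $\Sigma_0$ or a periodic branch contained in $K$, so that $L(\Sigma)\subset K\subset X$. By minimality $\mc O(L(\Sigma))=X$, and Lemma \ref{lem:contain} gives $\Sigma_0\subset f^j(L(\Sigma))$ for some $j$. Hence
$$K\subset\ol{\Sigma_0}\subset f^j(L(\Sigma))\subset f^j(K).$$
Since $K$ is periodic, all these sets are equal, and the claim follows.
\end{proof}

\subsection{Finding four branches}

\begin{claim}\label{cl:saddle}
For every periodic branch $\Sigma\subset K$ there is a saddle in $K$ each of whose four branches either meets $\Sigma$ or is contained in $K$.
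\end{claim}

\begin{proof}
Suppose not, and let $F$ be an even iterate preserving $\Sigma$. For each $q\in K\cap\fix(F)$ we choose a compact arc $\beta_q$ starting at $q$, which is disjoint from $\Sigma$, is not contained in $K$, and contains all fixed points of $F$ close to $q$. If $q$ is a saddle, it is an isolated fixed point, and we take an initial segment of a branch which is disjoint from $\Sigma$ and not contained in $K$. If $q$ is neutral, we use the coordinates \eqref{eq:chart} for $F^2$. By Claim \ref{cl:side} we may assume that $K\subset\{u\geq0\}$ near $q$ and that $\{u>0\}$ is repelling. We then take a short segment of $\{u\leq0,\ v=0\}$.

In both cases $q$ is isolated in $K\cap\fix(F)$, so this set is finite. By Lemma \ref{lem:attractor} there is a closed disk $N$ with $K\subset\inter N$, so small that $N\cap\fix(F)\subset\bigcup_q\beta_q$ and no $\beta_q$ is contained in $N$. In $\SS^2=\R^2\cup\{\infty\}$, the set
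$$A=(\SS^2\sm\inter N)\cup\bigcup_q\beta_q$$
is a continuum which contains $\fix(F)$ and is disjoint from $\Sigma$. The component of $\SS^2\sm A$ containing $\Sigma$ is thus an open topological disk without fixed points. By Lemma \ref{lem:local}, $\Sigma$ is embedded. But $\Sigma\subset K=L(\Sigma)$ by Claim \ref{cl:dense}.
\end{proof}

We apply Claim \ref{cl:saddle} twice. Applied to $\Sigma_0$, it gives a saddle $q_1\in K$ all of whose branches meet $K$. By Lemma \ref{lem:contain}, both unstable branches of $q_1$ lie in $K\subset\ol\Gamma$. If neither stable branch of $q_1$ were trapped, $W^s(q_1)$ would contain a cross-cut through $q_1$ disjoint from $\Gamma$, and $\ol\Gamma$ could not meet both of its sides. So $q_1$ has a trapped stable branch $\Gamma_1$, and $\Gamma_1\subset K$ by Lemma \ref{lem:contain}.

Applied to $\Gamma_1$, the claim gives a saddle $q_2\in K$. Its unstable branches meet $K$, so they are contained in $K$. Its stable branches are also contained in $K$, because a stable branch which meets $\Gamma_1$ is equal to $\Gamma_1$. The four branches of $q_2$ are pairwise disjoint by Claim \ref{cl:disjoint}, and each one accumulates on all of $K$ by Claim \ref{cl:dense}. Let $F$ be an even iterate preserving each of them. Lemma \ref{lem:4branch} says that every point of $K$ is fixed by $F$. This is absurd, since $K$ contains these branches, and Theorem \ref{th:connection} is proved. \qed

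\section{Random perturbations: proof of Theorem \ref{th:generic}}

\subsection{The perturbations}
Fix a finite $r\geq2$ and a $C^r$ family $(f_a)$ with $a\in P=[0,1]^d$. Let $\chi$ be a $C^\infty$ function equal to $1$ on $B(0,2)$ and supported in $B(0,3)$. For $j\geq1$ let $G_j=\D\cap2^{-j}\Z^2$. Given $\kappa>0$, define
$$h_\omega(y)=\sum_{j\geq1}\sum_{q\in G_j}\chi\big(2^j(y-q)\big)\,\omega_{j,q},$$
where the \emph{amplitudes} $\omega_{j,q}\in\R^2$ are independent and uniformly distributed in $B(0,\kappa2^{-(r+1)j})$. Let $\PP$ be the law of $\omega=(\omega_{j,q})$. For each $j$ the supports have bounded overlap, so the series converges in $C^r$ uniformly in $\omega$, and $\|h_\omega\|_{C^r}=O(\kappa)$.

\begin{theorem}\label{th:random}
If $\kappa$ is small enough, then for $\PP$-almost every $\omega$ and every $a\in P$, the map $f_a+h_\omega$ belongs to $\mc D^r$ and has no trapped measure.
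\end{theorem}

The general method of combining a product measure on perturbations with a discretization is familiar from the theory of prevalence \cite{HSY,KH}.

Fix $\kappa$ so small that all the families $g_a=f_a+h_\omega$ lie in $\mc D^r$ and satisfy the following, with constants $M\geq2$, $c>0$ and $0<\delta<1$ independent of $a$ and $\omega$:
\begin{itemize}
\item $|\det Dg_a|\leq e^{-2c}$ and $\dist(g_a(\D),\bd\D)>\delta$;
\item $M$ bounds $\|Dg_a\|$, $\|(Dg_a)^{-1}\|$ and the Lipschitz constant of $Dg_a$;
\item $|g_a(y)-g_{a'}(y)|\leq M|a-a'|$ for all $y\in\D$.
\end{itemize}
Then $g_a^m(\D)$ has area at most $\pi e^{-2cm}$, and by induction
\begin{equation}\label{eq:parameter}
|g_a^m(y)-g_{a'}^m(y')|\leq M^m|y-y'|+(2M)^m|a-a'|.
\end{equation}
Fix $H\geq\max\{8M^2/\delta,\ 2Me^c\}$.

\begin{lemma}\label{lem:thick}
Let $m\geq1$. If $y'\in g_{a'}^{m+1}(\D)$, $|y-y'|\leq H^{-m}$ and $|a-a'|\leq H^{-m}$, then $y\in g_a^m(\D)$.
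\end{lemma}

\begin{proof}
Write $y'=g_{a'}^m(w)$ with $w\in g_{a'}(\D)$. Since $B(w,\delta)\subset\D$, the bound on the inverse derivative shows that $g_a^m(\D)$ contains $B(g_a^m(w),\delta M^{-m})$. By \eqref{eq:parameter}, $|y-g_a^m(w)|\leq2(2M)^mH^{-m}\leq\delta M^{-m}$.
\end{proof}

We will use the following notation. Given a tuple $Q=(q_1,\dots,q_k)$ of distinct points of some $G_j$, we write $\rho=2^{-j}$, $\xi_i=\omega_{j,q_i}$ and $S=\bigcup_iB(q_i,3\rho)$. From now on, $(g_a)$ denotes the family obtained from $(f_a+h_\omega)$ by replacing $\xi_1,\dots,\xi_k$ with $0$. This family is independent of $\xi_1,\dots,\xi_k$, and it satisfies the estimates above. If the balls forming $S$ are pairwise disjoint, then $f=f_a+h_\omega$ satisfies
\begin{equation}\label{eq:translation}
f=g_a\ \text{ outside } S,\qquad f=g_a+\xi_i\ \text{ on } B(q_i,2\rho).
\end{equation}

\subsection{Connections and sinks}

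\begin{proposition}\label{pro:connections}
Almost surely, no map $f_a+h_\omega$ has a saddle connection or a trapped hyperbolic sink.
\end{proposition}

\begin{proof}
Fix $k$ with $2ck>d\log H$. For a $k$-tuple $Q$ as above, let $E_Q$ be the following event: for some $a$, the map $g_a$ has a hyperbolic periodic point $p$ with eigenvalues of different moduli, and $W^s(p)$ contains nondegenerate arcs $J_1,\dots,J_k\subset\inter\D$ with
$$J_i-\xi_i\subset\Lambda(g_a).$$
This event is a projection of a Borel subset of a Polish space, so it is measurable. There are countably many tuples $Q$.

Suppose that $f=f_a+h_\omega$ has a branch $\Gamma\subset W^s(p)$ which is a saddle connection or a trapped branch of a sink. Choose a compact arc $J\subset\Gamma$ with pairwise disjoint iterates. Its forward iterates converge to the orbit of $p$. Its backward iterates converge to a periodic orbit in the first case, and leave every compact subset of the basin of $p$ in the second. So $J$ has an open neighborhood $V$ disjoint from all $f^m(J)$ with $m\neq0$. Choose $k$ distinct points $y_i\in J$. For large $j$ there are $q_i\in G_j$ with $|q_i-y_i|\leq\rho$ such that the balls forming $S$ are pairwise disjoint and contained in $V$. By \eqref{eq:translation}, $g_a$ agrees with $f$ near the orbit of $p$ and on every $f^m(J)$ with $m\neq0$. Hence $f(J)$ lies in the stable manifold of $p$ for $g_a$, and $J\subset\Lambda(g_a)$. For $y\in J$ near $y_i$ we have $f(y)-\xi_i=g_a(y)\in\Lambda(g_a)$. Thus $\omega\in E_Q$.

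It remains to show that $\PP(E_Q)=0$. Fix all amplitudes except $\xi_1,\dots,\xi_k$, so that the family $(g_a)$ is fixed. Periodic points as in the definition of $E_Q$ have local continuations, and their (strong) local stable manifolds have parametrizations which are $C^1$ in the point and in $a$. Countably many such continuations account for all of these periodic points. Taking rational points in the parametrizations, and their preimages, we obtain countably many $C^1$ maps $\gamma$, defined on relatively open subsets of $P$, with the following property: for each $a$, the points $\gamma(a)$ include a dense subset of every arc in $\inter\D$ of these stable manifolds.

Consequently, if $E_Q$ holds, then $(\xi_1,\dots,\xi_k)$ lies in one of countably many sets of the form
$$\Xi=\{(\xi_i):\text{ there is } a\in P' \text{ with } \gamma_i(a)-\xi_i\in\Lambda(g_a)\text{ for all } i\},$$
where $P'\subset P$ is a closed cube and $\gamma_1,\dots,\gamma_k$ are Lipschitz on $P'$. Cover $P'$ by $O(H^{dm})$ subsets on which $a$ and the $\gamma_i(a)$ vary by at most $H^{-m}$, and choose a point $a_0$ in each. By Lemma \ref{lem:thick}, $\Xi$ is covered by the corresponding products $\prod_i(\gamma_i(a_0)-g_{a_0}^m(\D))$. Its Lebesgue measure is therefore $O(H^{dm}e^{-2ckm})$ for every $m$, hence zero. We conclude by Fubini's theorem.
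\end{proof}

\subsection{Slowly returning balls}

\begin{lemma}\label{lem:slow}
Suppose that $f=f_a+h_\omega$ has a trapped measure $\mu$ with $\lambda^+=0$. Then there are a nondegenerate arc $J\subset\Lambda(f)$ and a point $z\in J$ with the following property. For every $\eps>0$ and all large $n$, letting $R=e^{-5\eps n}$, $B=B(z,R)$ and $\sigma=\|Df^n(z)\|$, we have:
\begin{itemize}
\item[(a)] $\diam f^n(J)\leq e^{-cn}$;
\item[(b)] $\sigma\geq e^{-\eps n}$, and $\|Df^n(y)-Df^n(z)\|\leq\sigma/10$ for all $y\in B$;
\item[(c)] $f^l(B)\cap B=\emptyset$ for $1\leq l\leq n$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x$ be a typical point of $\mu$, and let $J$ be a compact arc in a trapped branch of $x$. Since $\lambda^-\leq-2c$, property (S1) gives (a), and also $|f^l(y)-f^l(x)|=O(e^{-cl})$ for $y\in J$. As $J$ is a $C^1$ arc, the length of $J\cap B(f^l(x),l^{-2})$ is $O(l^{-2})$. By the Borel--Cantelli lemma, some non-periodic point $z\in J$ lies in only finitely many of these balls. Thus there is $c_0>0$ such that
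\begin{equation}\label{eq:return}
|f^l(z)-z|\geq c_0l^{-2}\quad\text{for all } l\geq1.
\end{equation}

Let $A_n$ be the maximum of $\|Df^l(f^m(w))\|$ over $w\in\{x,z\}$ and $l,m\geq0$ with $l+m\leq n$. We claim that $A_n=e^{o(n)}$. Given $\eta>0$, since $\lambda^+=0$ there is $N$ such that the continuous function $\Phi=\max\{0,\log\|Df^N\|\}$ satisfies $\int\Phi\,d\mu<\eta N$. Both $x$ and $z$ are generic for $\mu$, so $\sum_{i<n}\Phi(f^i(w))\leq\eta Nn$ for large $n$. Cut the time interval from $m$ to $m+l$ into blocks of length $N$ and two shorter remainders, and average over the $N$ ways of doing so. This gives $\log A_n\leq\eta n+2N\log M$, which proves the claim.

We now use twice the identity
\begin{equation}\label{eq:telescope}
Df^l(y)-Df^l(w)=\sum_{i=0}^{l-1}Df^{l-i-1}(f^{i+1}(w))\,\big[Df(f^i(y))-Df(f^i(w))\big]\,Df^i(y).
\end{equation}
First, fix $0<\eta<1$ and let $m=\lfloor\eta n\rfloor$. We have
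$$\|Df^{n-m}(f^m(x))\|\geq\|Df^n(x)\|/A_n\geq e^{-o(n)}.$$
By \eqref{eq:telescope}, this matrix differs from $Df^{n-m}(f^m(z))$ by $O(nA_n^2e^{-cm})$, which is exponentially small. Hence
$$\sigma\geq M^{-m}\|Df^{n-m}(f^m(z))\|\geq M^{-\eta n}e^{-o(n)}.$$
Since $\eta$ is arbitrary, $\sigma\geq e^{-\eps n}$ for large $n$.

Second, let $A=e^{\eps n}$, which exceeds $A_n$ for large $n$. We show by induction on $l\leq n$ that $\|Df^l\|\leq2A$ on $B$. If this holds for all $i<l$, then $|f^i(y)-f^i(z)|\leq2AR$ for those $i$ and all $y\in B$, and \eqref{eq:telescope} gives
$$\|Df^l(y)-Df^l(z)\|\leq4nMA^3R=4nMe^{-2\eps n}\leq e^{-\eps n}/10$$
for large $n$. This completes the induction and proves (b). Finally, $f^l(B)\subset B(f^l(z),2AR)$, and $R+2AR<c_0n^{-2}$ for large $n$. So (c) follows from \eqref{eq:return}.
\end{proof}

\subsection{Measures with a zero exponent}

\begin{proposition}\label{pro:zero}
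Almost surely, no map $f_a+h_\omega$ has a trapped measure with a zero exponent.
\end{proposition}

\begin{proof}
Set
$$\theta=\frac{c}{2\log H},\qquad\eps=\frac{c\theta}{10(r+2)},$$
and fix an integer $k$ with $kc\theta>(d+2)\log H$. Note that $\theta\leq1/2$ and $\eps<c/6$. For large $n$, let $R=e^{-5\eps n}$ and $m=\lfloor\theta n\rfloor$, so that $H^{-m}\geq e^{-cn/2}$. Choose $j=j(n)$ such that $\rho=2^{-j}$ satisfies
$$\frac{R}{40kM}<\rho\leq\frac{R}{20kM}.$$
Let $t_i=10iM\rho$ for $1\leq i\leq k$, so that $R/(4k)\leq t_i\leq R/2$.

For a $k$-tuple $Q$ of distinct points of $G_j$, let $E_{n,Q}$ be the event that there exist $a\in P$ and points $z,z_1,\dots,z_k$, with $B(z,R)\subset\D$, such that:
\begin{itemize}
\item[(1)] $\sigma=\|Dg_a^n(z)\|\geq e^{-\eps n}$, and $\|Dg_a^n(y)-Dg_a^n(z)\|\leq\sigma/10$ on $B(z,R)$;
\item[(2)] $|z_i-z|=t_i$ and $|g_a^n(z_i)-g_a^n(z)|\leq e^{-cn}$ for each $i$;
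\item[(3)] $z_i-\xi_i\in g_a^n(\D)$ for each $i$.
\end{itemize}
This event is closed in the product topology. Let $E_n$ be the union of the $E_{n,Q}$ over all such $Q$. The proposition follows from the next two claims.

\begin{claim}\label{cl:event}
If some $f=f_a+h_\omega$ has a trapped measure with a zero exponent, then $\omega\in E_n$ for all large $n$.
\end{claim}

Take $J$, $z$ and $B$ from Lemma \ref{lem:slow}. For large $n$ there are points $z_i\in J$ with $|z_i-z|=t_i$. Their preimages $y_i=f^{-1}(z_i)$ lie in $\Lambda(f)$ and are at least $10\rho$ apart. Choose $q_i\in G_j$ with $|q_i-y_i|\leq\rho$. The balls $B(q_i,3\rho)\subset B(y_i,4\rho)$ are pairwise disjoint, and $f(S)\subset\bigcup_iB(z_i,4M\rho)\subset B$.

By Lemma \ref{lem:slow}(c), $f^l(B)$ is disjoint from $S$ for $0\leq l<n$. So $g_a^n=f^n$ near $B$, which gives (1) and (2). For the same reason $f^{-l}(y_i)\notin S$ for $1\leq l\leq n$, since otherwise both $f^{-l}(z_i)$ and $z_i$ would be in $B$. Hence $y_i\in g_a^n(\D)$, and by \eqref{eq:translation} we get $z_i-\xi_i=g_a(y_i)\in g_a^n(\D)$. This proves Claim \ref{cl:event}.

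\begin{claim}\label{cl:probability}
$\PP(E_n)\to0$ as $n\to\infty$.
\end{claim}

Fix $Q$ and all amplitudes except $\xi_1,\dots,\xi_k$. Divide $P\times\D$ into $O(H^{(d+2)n})$ cells of diameter at most $H^{-n}$. Consider a cell which contains a pair $(a,z)$ with $B(z,R)\subset\D$ satisfying (1), and fix one such pair. This choice does not involve the $\xi_i$. Let
$$Y_i=\{y:|y-z|=t_i,\ |g_a^n(y)-g_a^n(z)|\leq5e^{-cn}\}.$$

We show that for large $n$ the set $Y_i$ is covered by two balls of radius $H^{-m}/2$. Let $e$ be a unit vector most expanded by $Dg_a^n(z)$, so that $|Dg_a^n(z)w|\geq\sigma|\langle w,e\rangle|$ for all $w$. By (1) and the mean value inequality,
\begin{equation}\label{eq:cone}
|\langle y-y',e\rangle|\leq\tfrac1{10}|y-y'|+\tau\qquad\text{for } y,y'\in Y_i\cup\{z\},
\end{equation}
where $\tau=10e^{-(c-\eps)n}$. Since $6\eps<c$, we have $\tau\leq t_i/10$ for large $n$. Taking $y'=z$, we see that $Y_i$ lies in the two arcs of the circle $|y-z|=t_i$ on which $|\langle y-z,e\rangle|\leq t_i/5$. A chord of either arc makes an angle of at most $\arcsin(1/5)$ with the direction of $e$. So two points $y,y'\in Y_i$ of the same arc satisfy $|\langle y-y',e\rangle|\geq\frac9{10}|y-y'|$, and \eqref{eq:cone} gives $|y-y'|\leq2\tau\leq H^{-m}/2$, as required.

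Now suppose that $a',z',z_1',\dots,z_k'$ satisfy (1)--(3), with $(a',z')$ in the same cell. By \eqref{eq:parameter} and the inequality $H\geq2Me^c$, the point $g_a^n(z_i'+z-z')$ is within $2e^{-cn}$ of $g_{a'}^n(z_i')$, and $g_a^n(z)$ is within $2e^{-cn}$ of $g_{a'}^n(z')$. Hence $z_i'+z-z'\in Y_i$. Therefore $z_i'$ is within $H^{-m}/2+H^{-n}\leq H^{-m}$ of the center $\zeta$ of one of the two balls covering $Y_i$. By (3) we have $z_i'-\xi_i\in g_{a'}^{m+1}(\D)$, and Lemma \ref{lem:thick} yields
$$\xi_i\in\zeta-g_a^m(\D).$$

Thus each cell confines each $\xi_i$ to a fixed set of area at most $2\pi e^{-2cm}$. The $\xi_i$ are independent and uniformly distributed in a disk of area $\pi\kappa^2\rho^{2r+2}$. Summing over the cells and over the $O(\rho^{-2k})$ tuples $Q$, we get
$$\PP(E_n)=O\Big(H^{(d+2)n}\big(e^{-2cm}\rho^{-2r-4}\big)^k\Big)=O\big(H^{(d+2)n}e^{-kc\theta n}\big),$$
because $\rho^{-2r-4}=O(e^{10(r+2)\eps n})=O(e^{c\theta n})$. This tends to $0$ by the choice of $k$.
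\end{proof}

\begin{proof}[Proof of Theorem \ref{th:random}]
By Propositions \ref{pro:connections} and \ref{pro:zero}, almost surely every map $f_a+h_\omega$ satisfies the hypotheses of Theorem \ref{th:connection} and has no trapped sink. We showed in Section \ref{sec:connection} that under those hypotheses no other measure is trapped.
\end{proof}

\subsection{The Baire argument}
Let $\mc U^r\subset\mc D^r$ be the set of maps without trapped measures. Its elements are mildly dissipative by Lemma \ref{lem:trapped}. Sinks were allowed in the definition of a trapped measure for the sake of the next lemma.

\begin{lemma}\label{lem:Gdelta}
The set $\mc D^2\sm\mc U^2$ is a countable union of closed subsets of $\mc D^2$.
\end{lemma}

\begin{proof}
Given rational numbers $0<\alpha<\beta$ and an integer $N\geq1$, let $T(f)$ be the set of points $x$ which belong to a continuum $J\subset\Lambda(f)$ such that $\diam J\geq1/N$ and
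$$\diam f^n(J)\leq Ne^{-\beta n},\qquad\|Df^n(x)\|\geq e^{-\alpha n}/N\qquad\text{for all } n\geq0.$$
Let $\mc B_{\alpha,\beta,N}$ be the set of $f\in\mc D^2$ having a measure $\mu$, not necessarily ergodic, with $\mu(T(f))\geq1/N$.

If $f_i\to f$, then every limit of points $x_i\in T(f_i)$ is in $T(f)$, as one sees by taking a Hausdorff limit of the continua. In particular $T(f)$ is compact. Moreover, if $\mu_i$ is $f_i$-invariant and $\mu_i(T(f_i))\geq1/N$, then any weak limit $\mu$ is $f$-invariant and satisfies $\mu(T(f))\geq1/N$. So $\mc B_{\alpha,\beta,N}$ is closed.

If $f$ has a trapped measure, choose $\alpha,\beta$ with $\lambda^-<-\beta<-\alpha<\min\{\lambda^+,0\}$. By (S1), $f\in\mc B_{\alpha,\beta,N}$ for large $N$.

Conversely, let $f\in\mc B_{\alpha,\beta,N}$. Some ergodic measure $\mu$ has $\mu(T(f))>0$, and then $\lambda^+\geq-\alpha$. This measure is split: otherwise it would be a sink with both exponents at least $-\alpha$, and no other orbit could approach it at the rate $e^{-\beta n}$. Choose $\beta'\leq\beta$ with $\lambda^-<-\beta'<\min\{\lambda^+,0\}$, and let $s$ be the function given by (S2) for $\beta'$. By recurrence, for almost every $x\in T(f)$ there is $n$ with $Ne^{-\beta n}\leq s(f^n(x))$. Then $f^n(J)$ lies in a compact arc of $W^s(f^n(x))$. So $J$ is a nondegenerate arc of $W^s(x)$ which contains $x$ and lies in $\Lambda(f)$. By Lemma \ref{lem:trapped}(1), $\mu$ is trapped.
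\end{proof}

We can now prove Theorem \ref{th:generic}. Since $P$ is compact, the families which avoid a given set $\mc B_{\alpha,\beta,N}$ form a $C^2$-open set $\mc V_{\alpha,\beta,N}$. For finite $r$, Theorem \ref{th:random} with $\kappa\to0$ shows that every $C^r$ family is a $C^r$ limit of families in $\mc V_{\alpha,\beta,N}$. By openness, the approximating families may be taken of class $C^\infty$. As $r$ is arbitrary, $\mc V_{\alpha,\beta,N}$ is also dense in the space of $C^\infty$ families. By Baire's theorem, the intersection of these countably many sets is a dense $G_\delta$ in the space of $C^r$ families, for each $2\leq r\leq\infty$. By Lemma \ref{lem:Gdelta}, it consists of the families contained in $\mc U^r$. \qed

\subsection{Doubling cascades: proof of Theorem \ref{th:tresser}}
We use the following results, which are stated in \cite[\S1]{CPT}.

\begin{theorem}[Crovisier--Pujals--Tresser]\label{th:CPT}
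Let $f$ be a mildly dissipative diffeomorphism of the disk with zero entropy. Then $f$ is generalized Morse--Smale or infinitely renormalizable, and the latter holds if $f$ is a $C^1$ limit of diffeomorphisms with positive entropy. If the set of periods of $f$ is infinite, it is the union of a finite set and of sets $\{m_i2^j:j\geq0\}$, $1\leq i\leq\ell$, for some $\ell\geq1$.
\end{theorem}

An infinitely renormalizable map has infinitely many periods, by Brouwer's fixed point theorem. Hence every $f\in\mc U^r\cap\mc Z^r$ has the three properties listed in Theorem \ref{th:tresser}. Since a generic family is contained in $\mc U^r$, the statement on families follows.

Let $\mc I$ be the boundary of $\inter\mc Z^r$ in $\mc D^r$. By Lemma \ref{lem:Gdelta}, $\mc U^r\cap\mc I$ is a $G_\delta$ subset of $\mc I$, and it remains to see that it is dense. Let $\mc W\subset\mc D^r$ be a convex open neighborhood of a point of $\mc I$. It meets both $\inter\mc Z^r$ and $\mc D^r\sm\mc Z^r$, and the latter set is open by Katok's theorem \cite{katok}. Join these two open sets by a segment in $\mc W$. By the case $d=1$ of what we have just proved, a small perturbation of this segment is a path in $\mc W\cap\mc U^r$ which still joins them. This path meets $\mc I$, which completes the proof. \qed

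\end{document}
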